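\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title{A Renormalization Group Approach to the\\ Thermal Stiffening of Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that thermal fluctuations make the bending rigidity of a two-dimensional membrane diverge, as predicted by Nelson and Peliti in 1987. We consider small-slope surfaces in $\mathbb R^3$ whose Gaussian curvatures interact through the kernel $\lambda|k|^{-2-\eps}$, with $\lambda>0$ and $\eps\geq0$ small. In the hexatic case $\eps=0$ the effective rigidity is asymptotic to $(\frac{3\lambda}{8\pi}\log\frac1{|k|})^{1/2}$. For $\eps>0$ it grows with exact exponent $\eps/2$, and the membrane has a flat phase with long-range order of its normals. The main ingredient is a large field estimate that allows an unbounded renormalization of the Gaussian measure.
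\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The basic model of a tensionless elastic surface at positive temperature is the Gaussian membrane model. It is the measure on height functions formally given by
\[
\dd\mu(h)\propto\exp\Big(-\frac12\int|\Delta h|^2\Big)\dd h\,.
\]
The energy does not change when an affine function is added to $h$. This is the form that rotation invariance takes for small slopes. In dimension $d\geq3$ the slope $\nabla h$ has bounded variance, so the surface keeps an orientation. In the physical dimension $d=2$ this variance grows like the logarithm of the system size, and the orientation is lost. See \cite{CDH} for the scaling limits of $\mu$.

Nelson and Peliti \cite{NP} argued that internal order changes this picture. Integrating out the in-plane degrees of freedom produces a non-local interaction between Gaussian curvatures, which is quartic in $h$. They predicted that thermal fluctuations turn it into a bending rigidity that grows at long wavelengths. The predicted growth is logarithmic for hexatic order. For crystalline order it is a power law, which makes the slope variance bounded. The resulting \emph{flat phase} breaks a continuous symmetry in two dimensions.

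These predictions have been developed through perturbative and self-consistent calculations \cite{DGP,AL,LDR}; a recent review is \cite{Mou}. To our knowledge, neither the divergence of the rigidity nor a flat phase has been proved for a Gibbs measure of this type. The interaction is not convex, it vanishes on all cylinders, and no correlation inequality or reflection positivity is known for it.

Existing rigorous methods cover different situations. The renormalization group for non-convex gradient models \cite{GK,BY,ABKM} produces a bounded change of the stiffness. Long-range $\phi^4$ models have non-Gaussian fixed points \cite{BMS}, but their two-point exponent is the Gaussian one \cite{LSW}. A diverging field strength has been controlled for fermions \cite{BGPS}, which have no large field problem. The diverging diffusivity in a random incompressible flow \cite{CHT,ABK} is a close analogue in which the environment is quenched.

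\subsection{Membranes with interacting curvatures}

Let $\T=(\mathbb R/\Lambda\mathbb Z)^2$ with $\Lambda\geq1$. We say that a stationary field $\phi$ on $\T$ has covariance $C(k)$ if
\[
\E[\phi(x)\phi(0)]=\Lambda^{-2}\sum_{k\in(2\pi/\Lambda)\mathbb Z^2}C(k)e^{ik\cdot x}\,,
\]
where the zero mode is omitted if $C$ is singular there. As a short distance cut-off we fix a smooth radial probability density $\rho$, supported in the unit disc, with $\hat\rho\geq0$. Let $\mu$ be the centred Gaussian measure with covariance $\hat\rho(k)|k|^{-4}$. We study
\begin{equation}\label{eq:model}
\dd\nu(h)\propto e^{-\mathcal I(h)}\dd\mu(h)\,,\qquad
\mathcal I(h)=\tfrac12\big(\det\nabla^2h,\,\Xi\det\nabla^2h\big)_{L^2(\T)}\,,
\end{equation}
where $\Xi$ is the Fourier multiplier $\lambda\hat\rho(k)|k|^{-2-\eps}$. The coupling $\lambda$ is proportional to the temperature. The case $\eps=0$ is the small-slope hexatic membrane of \cite{NP}, and $\eps=2$ is the crystalline membrane.

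We write $G(k)$ for the covariance of $h$ under $\nu$. The \emph{effective bending rigidity} is
\[
\kappa_{\rm eff}(k)=\big(|k|^4G(k)\big)^{-1}.
\]

\subsection{Main results}

Define
\begin{equation}\label{eq:kappa}
\kappa(\ell)=\Big(1+\frac{3\lambda}{8\pi}\int_1^{\ell\vee1}t^{\eps-1}\dd t\Big)^{1/2}.
\end{equation}
Our main estimate identifies the effective rigidity with $\kappa(1/|k|)$, uniformly in the volume.

\begin{theorem}\label{thm:main}
There exist $\eps_0,C>0$ and $k_0\in(0,1)$, depending only on $\rho$, such that for all $\lambda\in(0,\eps_0]$, $\eps\in[0,\eps_0]$, $\Lambda\geq1$ and all modes $0<|k|\leq k_0$,
\[
\Big|\frac{\kappa(1/|k|)}{\kappa_{\rm eff}(k)}-1\Big|\leq C\Big(\eps+\frac1{\log(1/|k|)}+\frac1{\Lambda|k|}\Big)^{1/8}.
\]
\end{theorem}

\subsubsection{The hexatic membrane}

\begin{theorem}\label{thm:hex}
Let $\eps=0$ and $\lambda\in(0,\eps_0]$. Then
\[
\kappa_{\rm eff}(k)\sim\Big(\frac{3\lambda}{8\pi}\log\frac1{|k|}\Big)^{1/2}\qquad\text{as }|k|\to0\text{ and }\Lambda|k|\to\infty\,.
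\]
Moreover, $\E_\nu|\nabla h(0)|^2\sim\big(\frac{8}{3\pi\lambda}\log\Lambda\big)^{1/2}$ as $\Lambda\to\infty$.
\end{theorem}

The one-loop stiffening $\ell\,\dd\kappa/\dd\ell=3\lambda/(16\pi\kappa)$ of \cite{NP,DGP} is thus asymptotically exact for \eqref{eq:model}. It slows the divergence of the slope but does not stop it.

\subsubsection{The flat phase}

A slightly longer range is enough to order the unit normals $\mathbf n=(-\nabla h,1)/(1+|\nabla h|^2)^{1/2}$.

\begin{theorem}\label{thm:flat}
Let $\eps,\lambda\in(0,\eps_0]$. Then
\[
\sup_{\Lambda\geq1}\E_\nu|\nabla h(0)|^2<\infty\qquad\text{and}\qquad
\inf_{\Lambda\geq1}\E_\nu\Big|\Lambda^{-2}\int_\T\mathbf n\Big|^2>0\,.
\]
Moreover, $\kappa_{\rm eff}(k)\asymp|k|^{-\eps/2}$ when $|k|$ and $(\Lambda|k|)^{-1}$ are small enough, and $\E_\nu h(0)^2\asymp\Lambda^{2-\eps/2}$ for large $\Lambda$. The constants in these two comparisons depend only on $\rho,\eps,\lambda$.
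\end{theorem}

The kernel $\Xi$ corresponds to a Young modulus $|k|^{\eta_u}$ with $\eta_u=2-\eps$. The exponent $\eta=\eps/2$ therefore satisfies the relation $\eta_u+2\eta=2$ of Aronovitz and Lubensky \cite{AL}.

\begin{remark}
We do not reach the crystalline value $\eps=2$, which is strongly coupled at large scales. We also work throughout with the small-slope energy. The nonlinear corrections to the bending energy are expected to soften the membrane \cite{PL}, and to balance the hexatic stiffening eventually \cite{DGP}. They are not part of \eqref{eq:model}.
\end{remark}

The next remark describes the power counting and the main difficulty of the proof.

\begin{remark}
We use the standard representation of the interaction by a stress function. If $\chi$ is a Gaussian field with covariance $\Xi$, then
\begin{equation}\label{eq:HS}
e^{-\mathcal I(h)}=\E\,e^{iT(\chi,h)}\,,\qquad T(\chi,h)=\int_\T\chi\det\nabla^2h\,.
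\end{equation}
After the small scales are integrated out, all corrections to $T$ depend only on the Hessians $b=\nabla^2h$ and $\sigma=\nabla^2\chi$, and they are even in $b$. Up to small corrections, the dimensions are as follows.
\begin{center}
\begin{tabular}{c|cccc}
term&$1$&$b\otimes b$&$\sigma$&all others\\\hline
dimension&$0$&$2$&$2$&$\geq3$\\
treatment&divided out&moved into the Gaussian&has zero integral&contracted
\end{tabular}
\end{center}
The terms $b\otimes b$ accumulate without bound. Their counterterms can cancel all but a fraction $1/\kappa(\ell)$ of the Gaussian weight at scale $\ell$. The usual large field regulators need a fixed fraction of this weight to remain. We use instead weights that record the blocks, at all earlier scales, on which a counterterm was used. Section~\ref{sec:weights} shows that such a weight costs only a constant per recorded block.

The polymer algebra and the derivative norms follow Brydges and Yau \cite{BY} and Brydges \cite{Bry}. Finite range decompositions go back to \cite{BGM}, and the use of polynomials in the precision operator to construct them appears in \cite{Bau}.
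\end{remark}

\subsection{Notation and conventions}

We choose first a large integer $L$, then a large number $\fh$, and finally a small $\eps_0$. Constants $c,C$ depend only on $\rho$, and constants $C_L$ depend also on $L$. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $\rho$, $L$ and $\fh$, and on nothing else.

For $\ell\geq1$ the running coupling is $g(\ell)=\lambda^{1/2}\ell^{\eps/2}/\kappa(\ell)$. From \eqref{eq:kappa} we get $\ell\kappa'/\kappa=\frac3{16\pi}g^2$ and $g^{-2}=\lambda^{-1}\ell^{-\eps}+\frac3{8\pi}\int_1^\ell t^{-1-\eps}\dd t$. Hence
\begin{equation}\label{eq:g}
\bar g:=\sup g\leq3\eps_0^{1/2}\,,\qquad g(\ell)^2\leq C\big(\eps+1/\log\ell\big)\,.
\end{equation}
Both $\kappa$ and $g$ \emph{vary slowly}: between $\ell$ and $\ell'\geq\ell$ they change by a factor of at most $(\ell'/\ell)^{\eps_0}$. We use this without comment when summing geometric series.

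Set $\ell_j=L^{j-J}\Lambda$, with $J$ chosen so that $1\leq\ell_0<L$. For $j\geq0$ write $\kappa_j=\kappa(\ell_j)$ and $g_j=g(\ell_j)$. For $j\geq1$ write $\delta_j=\kappa_j-\kappa_{j-1}$, which is within a factor $C_L$ of $g_j^2\kappa_j$.

A \emph{$j$-block}, or block of level $j$, is a closed square of the grid $\ell_j\mathbb Z^2$ in $\T$. A \emph{$j$-polymer} $X$ is a non-empty connected union of $j$-blocks, and $|X|$ is the number of its blocks. Disjoint $j$-polymers are at distance at least $\ell_j$. The union of the $(j+1)$-blocks containing a block of $X$ is denoted by $\bar X$.

A Fourier multiplier has \emph{range} $r$ if its kernel is supported in the closed disc of radius $r$. Ranges add under products. For symmetric $2\times2$ matrices we set
\[
\{a,b\}=a_{11}b_{22}+a_{22}b_{11}-2a_{12}b_{12}\,,
\]
so that $\{b,b\}=2\det b$. Integration by parts shows that $\int_\T f_1\{\nabla^2f_2,\nabla^2f_3\}$ is symmetric in $f_1,f_2,f_3$.

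\section{A finite range decomposition with running rigidity}

\subsection{The height field}

At each scale we will add a real quadratic form $q_i$ on symmetric matrices to the bending energy. For a unit vector $e$ we write $a_j(e)=1+\sum_{i=1}^jq_i(e\otimes e)$.

\begin{definition}
The forms $q_1,\dots,q_j$ are \emph{admissible} if, for $1\leq i\leq j$,
\begin{equation}\label{eq:adm}
A^{-1}\delta_i|b|^2\leq q_i(b)\leq A\delta_i|b|^2\,,\qquad\|a_i/\kappa_i-1\|_\infty\leq g_i^{1/4}\,.
\end{equation}
The constant $A$ depends only on $\rho$ and $L$, and is fixed in Lemma~\ref{lem:pos}. The second bound holds automatically for $i=0$.
\end{definition}

Given admissible forms, start from $S_0=\hat\rho$ and define, for $0\leq i\leq j$,
\begin{gather*}
Q_i=|k|^4+\sum_{p=1}^iS_p\,q_p(k\otimes k)\,,\qquad
\gamma_i=c_0\int_0^{\ell_i}\frac{t^3}{\kappa(t)}\hat\rho(tk)\,\dd t\,,\qquad
R_i=(1-\gamma_iQ_i)^{n_0}\,,\\
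S_{i+1}=S_iR_i\,,\qquad\tilde\gamma_i=\frac{1-R_i}{Q_i}\,,\qquad
C_i=\frac{S_i}{Q_i}\,,\qquad\Gamma_i=S_i\tilde\gamma_i=\frac{S_i-S_{i+1}}{Q_i}\,.
\end{gather*}
The constant $c_0$ and the integer $n_0\leq C\log L$ are chosen in the next proof. We also write $R_{i,m}=R_i\cdots R_{m-1}$ and $\Gamma_{\leq j}=\Gamma_0+\dots+\Gamma_j$.

\begin{lemma}\label{lem:frd}
For $0\leq i\leq j$ we have $0\leq R_i\leq1$, and $R_i,\tilde\gamma_i,\Gamma_i,S_{i+1}$ have range $\ell_{i+1}/2$. Moreover, with constants that do not depend on $A$,
\begin{gather}
S_i\leq C_L(1+\ell_i|k|)^{-30}\,,\qquad(1-S_i)+(1-R_i)\leq C_L(\ell_i|k|)^2\,,\label{eq:S}\\
\gamma_i\leq\tilde\gamma_i\leq C_L\frac{\ell_i^4}{\kappa_i}\,,\qquad
\frac18\leq\frac{Q_i}{|k|^4\kappa(\ell_i\wedge|k|^{-1})}\leq8\,.\label{eq:Q}
\end{gather}
\end{lemma}

\begin{proof}
We use induction on $i$, and prove in addition that $R_i\leq L^{-30}$ for $|k|\geq1/\ell_i$. The bounds on $S_i$ follow from $S_i=\hat\rho R_{0,i}$ and the bounds on the earlier factors.

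Let $\tau=\ell_i\wedge|k|^{-1}$. Let $m\leq i$ be the largest index with $S_m(k)\geq\frac12$, or $m=0$ if there is none. Then $\tau\leq C_L\ell_m$, so
\[
Q_i/|k|^4\geq a_m/2\geq\kappa_m/4\geq\kappa(\tau)/8\,.
\]
For the upper bound, let instead $m\geq0$ be the smallest index with $\ell_m\geq\tau$. Then
\[
Q_i/|k|^4\leq2\kappa_m+\sum_{p>m}2\kappa_pL^{-30(p-m)}\leq8\kappa(\tau)\,.
\]

The symbol $\gamma_i$ is within a factor $C$ of $c_0\tau^4/\kappa(\tau)$. We can therefore choose $c_0$, depending only on $\rho$, so that $c(\tau|k|)^4\leq\gamma_iQ_i\leq(\tau|k|)^4\leq1$. Let $n_0$ be the least integer with $(1-c)^{n_0}\leq L^{-30}$. This gives the bounds on $R_i$ and on $\tilde\gamma_i=\gamma_i\sum_{p<n_0}(1-\gamma_iQ_i)^p$. Finally, $S_i,Q_i,\gamma_i$ have range $\ell_i$, so the four multipliers in the statement have range $(2n_0+1)\ell_i\leq\ell_{i+1}/2$.
\end{proof}

Since $Q_i$ increases with $i$, we also have $\Gamma_i+\dots+\Gamma_j\leq C_i$.

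\begin{lemma}\label{lem:acc}
Let $0<|k|\leq1$ and $m=j\wedge\min\{i\geq0:\ell_i|k|\geq1\}$. Then
\[
|k|^4a_m(k/|k|)\,\Gamma_{\leq j}(k)=1+O\big(g_m^2+|k|^2+(\ell_j|k|)^{-2}\big)\,.
\]
\end{lemma}

\begin{proof}
If $\ell_j|k|<1$, the left side is $O(1)$ by \eqref{eq:Q}. Otherwise $1\leq\ell_m|k|\leq L$. By \eqref{eq:adm} and \eqref{eq:S},
\[
\big|Q_i/|k|^4-a_m\big|\lesssim\sum_{p\geq1}L^{-2|p-m|}\delta_p+\sum_{i<p\leq m}\delta_p\lesssim g_m^2\kappa_mL^{|i-m|/2}\,.
\]
With \eqref{eq:Q} this gives $|k|^4a_m/Q_i=1+O(g_m^2L^{|i-m|})$. We multiply by $S_i-S_{i+1}\lesssim L^{-2|i-m|}$ and sum over $i\leq j$. The result is $S_0-S_{j+1}+O(g_m^2)$, and we conclude by \eqref{eq:S}.
\end{proof}

\subsection{The stress function and one integration step}

We decompose $\Xi=\sum_{j\geq0}\Xi_j$, where
\[
\Xi_j(k)=\lambda c_\eps\hat\rho(k)\int_{t_j}^{t_{j+1}}t^{1+\eps}\hat\rho(tk)\,\dd t\,,\qquad
c_\eps^{-1}=\int_0^\infty t^{1+\eps}\hat\rho(te)\,\dd t\,,
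\]
with $t_0=0$ and $t_j=\ell_j/4$ for $j\geq1$. Then $\Xi_j$ has range $\ell_{j+1}/2$, and
\begin{equation}\label{eq:Xi}
\begin{gathered}
c\,\mathbf 1_{\ell_j|k|\leq1}\leq\frac{\Xi_j}{\lambda\ell_j^{2+\eps}}\leq C_L(1+\ell_j|k|)^{-30}\,,\\
\Xi_{\leq j}=\lambda|k|^{-2-\eps}\Big(1+O\big(|k|^2+(\ell_j|k|)^{-2}\big)\Big)\,.
\end{gathered}
\end{equation}

Let $\phi_j$ and $\chi_j$ be independent Gaussian fields, taken modulo constants, with covariances $C_j$ and $\sum_{i\geq j}\Xi_i$. Let $\psi_j=(\nabla^2\phi_j,\nabla^2\chi_j)$ and
\[
Z_j(F)=\E\big[e^{iT(\chi_j,\phi_j)}F(\psi_j)\big]\,.
\]
The \emph{fluctuation fields} $z_j=(\zeta_j,\xi_j)$ are independent Gaussian fields with covariances $\Gamma_j$ and $\Xi_j$.

Let $\eta_j$ be a Gaussian field independent of $\phi_j$, with covariance $R_j\Gamma_j$. A covariance computation shows that
\begin{equation}\label{eq:rev}
\phi'=R_j\phi_j+\eta_j\qquad\text{and}\qquad\zeta_j=(1-R_j)\phi_j-\eta_j
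\end{equation}
are independent, with $\phi'$ taken modulo constants. Their sum is $\phi_j$ and their covariances are $R_jC_j$ and $\Gamma_j$. Tilting the law of $\phi'$ by $\exp(-\frac12\int q_{j+1}(\nabla^2\phi'))$ changes its covariance to $C_{j+1}$.

From now on $\psi=(b,\sigma)$ denotes an arbitrary pair of $C^1$ fields of real symmetric matrices on $\T$. Define
\[
\theta_j=\tfrac12\xi_j\{b+\nabla^2\zeta_j,b+\nabla^2\zeta_j\}+\zeta_j\{\sigma,b\}
+\tfrac12\{\sigma,\zeta_j\nabla^2\zeta_j-\E[\zeta_j\nabla^2\zeta_j]\}\,.
\]
Then $\E\theta_j=0$. If $\psi=(\nabla^2\phi',\nabla^2\chi')$, the symmetry of the trilinear form gives
\[
T(\chi'+\xi_j,\phi'+\zeta_j)=T(\chi',\phi')+\int_\T\theta_j\,.
\]
Hessians have zero integral. Hence, for any linear form $l_{j+1}$,
\begin{equation}\label{eq:step}
Z_j(F)=N_j\,Z_{j+1}\Big(\E\big[e^{\int_\T V_j}F(\,\cdot+\nabla^2z_j)\big]\Big)\,,\qquad
V_j=i\theta_j+\tfrac12q_{j+1}(b)+l_{j+1}(\sigma)\,,
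\end{equation}
where $N_j>0$ does not depend on $F$.

\section{The renormalization group map}

\subsection{Weights and norms}

For a union of blocks $X$ we set $\|\psi\|_{j,X}=\|b\|_{j,X}+\|\sigma\|_{j,X}$, where
\[
\|b\|_{j,X}=\frac{\ell_j\kappa_j^{1/2}}{\fh}\sup_X\big(|b|+\ell_j|\nabla b|\big)\,,\qquad
\|\sigma\|_{j,X}=\frac{\ell_j^2}{\fh g_j\kappa_j}\sup_X\big(|\sigma|+\ell_j|\nabla\sigma|\big)\,.
\]
For an $m$-block $B$ with $m\geq1$ we set
\begin{gather*}
\|z_{m-1}\|_B=\frac1\fh\sup_B\Big(\sum_{|\alpha|\leq2}\kappa_m^{1/2}\ell_m^{|\alpha|-1}|\partial^\alpha\zeta_{m-1}|+\frac{|\xi_{m-1}|}{g_m\kappa_m}\Big)\,,\\
v_B(\psi)=\frac12\int_Bq_m(b)+\|\psi\|_{m,B}+\|z_{m-1}\|_B\,.
\end{gather*}

\begin{definition}
A \emph{history} at level $j$ is a set $\omega$ of blocks $B$ with levels $m(B)\in\{1,\dots,j\}$. Its \emph{weight} is
\[
W^j_\omega(\psi)=\E\exp\sum_{B\in\omega}v_B\Big(\psi+\sum_{m(B)\leq i<j}\nabla^2z_i\Big)\,.
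\]
\end{definition}

We now state the large field estimate. Its proof is deferred to Section~\ref{sec:weights}.

\begin{lemma}[Weights]\label{lem:W}
If $q_1,\dots,q_j$ are admissible, then $\E\,W_\omega^j(\psi_j)\leq2^{|\omega|}$ for every history $\omega$ at level $j$.
\end{lemma}

We will use the following properties of the weights.
\begin{itemize}
\item They are convex and even, so $W^j_\omega(t\psi)\leq W^j_\omega(\psi)$ for $|t|\leq1$.
\item By Jensen's inequality, Lemma~\ref{lem:W} remains true when $\psi_j$ is replaced by a centred Gaussian field of smaller covariance. This applies to $0$ and to $\nabla^2(z_j+\dots+z_m)$.
\item In particular $W^j_\omega(0)$ and $W^{j+1}_\omega(0)$ are at most $2^{|\omega|}$. The quadratic part of the exponent is then strictly dominated by the Gaussian action of the $z_i$, so these weights are finite for every $\psi$.
\item If $\omega$ and $\omega'$ lie in disjoint $j$-polymers, then $W^j_{\omega\cup\omega'}=W^j_\omega W^j_{\omega'}$ by the finite range property. The same holds for more than two polymers.
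\end{itemize}

Let $F$ be a complex function of $\psi|_X$ that is $C^3$ on finite-dimensional subspaces. Define
\[
|F|_\psi=\sum_{p=0}^3\frac1{p!}\sup\big\{|\dd^pF(\psi)(\dot\psi_1,\dots,\dot\psi_p)|:\|\dot\psi_r\|_{j,X}\leq1\big\}\,.
\]
This quantity is submultiplicative, and it does not increase when $j$ or $X$ increases. Let $\|F\|_{j,X}$ be the infimum of $\sum_\omega c_\omega$ over all $c_\omega\geq0$, indexed by the histories in $X$, such that
\[
|F|_\psi\leq\sum_\omega c_\omega2^{-|\omega|}W^j_\omega(\psi)\qquad\text{for all }\psi\,.
\]
Convexity of the weights gives the domination needed to differentiate under Gaussian expectations.

An \emph{activity} at level $j$ is a family of such functions $K(X)$, indexed by the $j$-polymers. We set
\[
\|K\|=\sup_B\sum_{X\supset B}2^{|X|}\|K(X)\|_{j,X}\,,\qquad
\cZ(K)=\sum_{\{X_1,\dots,X_n\}\text{ disjoint}}\ \prod_{r=1}^nK(X_r)\,,
\]
where $B$ ranges over the $j$-blocks and the empty family contributes $1$.

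\subsection{Definition of the map}

We start from $K_0=0$. Given $K_j$ with $j<J$, let $F_X(\psi)=\E K_j(X,\psi+\nabla^2z_j)$. For constant matrices $b,\sigma$ and a symbol $u$, set
\begin{gather*}
P_X(b,\sigma)=\dd F_X(0)(0,\sigma)+\tfrac12\dd^2F_X(0)\big((b,0),(b,0)\big)\,,\\
\beta[u](b)=\Lambda^{-2}\sum_ku(k)\{b,k\otimes k\}^2\,.
\end{gather*}
We define $q_{j+1}$, $l_{j+1}$ and, for each $(j+1)$-polymer $U$, a constant $c_j(U)$ by
\begin{equation}\label{eq:defq}
\tfrac12q_{j+1}(b)+l_{j+1}(\sigma)=\tfrac12\beta[\Xi_j\Gamma_j](b)-\Lambda^{-2}\sum_XP_X(b,\sigma)\,,\qquad
c_j(U)=\sum_{\bar X=U}F_X(0)\,.
\end{equation}

We introduce three kinds of \emph{objects}, each with a value and a support:
\begin{itemize}
\item a $j$-polymer $X$, with value $K_j(X,\psi+\nabla^2z_j)$ and support $\bar X$;
\item a $(j+1)$-block $B$, with value $e^{\int_BV_j}-1$ and support $B$;
\item a $(j+1)$-polymer $U$, with value $-c_j(U)$ and support $U$.
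\end{itemize}
We call them old, new and constant objects. Consider the sets of objects whose old objects are pairwise disjoint and whose supports have union $U$. We let $K_{j+1}(U)$ be the sum over these sets of the expected product of the values. Expanding the products below and using the finite range of $z_j$, we get
\begin{equation}\label{eq:RG}
\prod_U\big(1-c_j(U)\big)\;\E\big[e^{\int_\T V_j}\cZ(K_j)(\psi+\nabla^2z_j)\big]=\cZ(K_{j+1})(\psi)\,.
\end{equation}

By induction, $K_j$ is even in $b$, and it is covariant under translations by $\ell_j\mathbb Z^2$ and under $x\mapsto-x$. It also satisfies $\overline{K_j(X,b,\sigma)}=K_j(X,b,-\sigma)$. In particular $q_{j+1}$ and $c_j$ are real, and $l_{j+1}$ is imaginary.

\subsection{Estimates on the map}

In this subsection $q_1,\dots,q_{j+1}$ are assumed admissible.

\begin{lemma}[Contraction]\label{lem:contr}
Let $K$ be any activity at level $j$, and define $F_X,P_X$ from it as above. Let $x\in X$, let $U\supset X$ be a $(j+1)$-polymer, and put $\mathcal N=2^{|U|}\|K(X)\|_{j,X}$. Then
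\begin{align}
\|F_X-F_X(0)\|_{j+1,U}&\leq CL^{-1}\mathcal N\,,\label{eq:c1}\\
\|F_X-F_X(0)-\dd F_X(0)(b(x),0)\|_{j+1,U}&\leq C|X|L^{-2}\mathcal N\,.\label{eq:c2}
\end{align}
If $K$ is even in $b$, then
\begin{equation}\label{eq:c3}
\|F_X-F_X(0)-P_X(\psi(x))\|_{j+1,U}\leq C|X|L^{-3}\mathcal N\,.
\end{equation}
Finally, $\|P_X(\psi(x))\|_{j+1,U}\leq CL^{-2}\mathcal N$, and for this bound it is enough that $U\ni x$.
\end{lemma}

\begin{proof}
Put $r=\|\psi\|_{j+1,U}$. Two points of $X$ are joined inside $X$ by a path of length at most $2|X|\ell_j$. The definition of the norms therefore gives
\begin{align*}
\|b\|_{j,X}&\leq L^{-1}r\,,&\|b-b(x)\|_{j,X}&\leq C|X|L^{-2}r\,,\\
\|\sigma\|_{j,X}&\leq2L^{-2}r\,,&\|\sigma-\sigma(x)\|_{j,X}&\leq C|X|L^{-3}r\,.
\end{align*}
The same bounds apply to the directions $\dot\psi$.

Take coefficients $c_\omega$ as in the definition of $\|K(X)\|_{j,X}$. At level $j$ we have $|F_X|_{t\psi}\leq\bar W(\psi)$ for $|t|\leq1$, where $\bar W=\sum c_\omega2^{-|\omega|}W^{j+1}_\omega$. For $p\leq3$, the Taylor remainder of $F_X$ of order $p$ at zero thus satisfies $|\cdot|_\psi\leq CL^{-p}(1+r)^3\bar W(\psi)$ at level $j+1$.

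The Taylor terms not subtracted in the statement are bounded by the four inequalities above. So is the effect of replacing $\psi$ by $\psi(x)$ in the subtracted terms. In \eqref{eq:c3} the terms linear in $b$ vanish. To return to the norm, we use
\[
(1+r)^32^{-|\omega|}W^{j+1}_\omega\leq C\,2^{|U|}\,2^{-|\omega\cup U|}W^{j+1}_{\omega\cup U}\,,
\]
where $\omega\cup U$ is obtained by adding the blocks of $U$ to $\omega$. For the last claim we use $\bar W(0)\leq\sum c_\omega$.
\end{proof}

\begin{proposition}\label{prop:step}
If $\|K_j\|\leq g_j$, then $\|K_{j+1}\|\leq CL^{-1}\|K_j\|+O(g_j^2)$. If moreover $\|K_j\|\lesssim g_j^2$, there is an activity $\cE_{j+1}$ with $\|\cE_{j+1}\|\lesssim g_j^3$ such that
\begin{equation}\label{eq:second}
\begin{aligned}
\sum_UK_{j+1}(U)={}&\sum_X\big(F_X-F_X(0)\big)+\int_\T\big(\tfrac12q_{j+1}(b)+l_{j+1}(\sigma)\big)\\
&-\frac12\E\Big(\int_\T\theta_j\Big)^2+\sum_U\cE_{j+1}(U)\,.
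\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Let $B$ be a $(j+1)$-block, $V_B=\int_BV_j$ and $r=1+\|\psi\|_{j+1,B}+\|z_j\|_B$. The normalization of the fields gives $|\int_B\theta_j|_\psi\lesssim g_jr^3$. The rest of $V_B$ is $O((g_j^2+\|K_j\|)r^2)$, by \eqref{eq:adm} and \eqref{eq:defq}. Since $\operatorname{Re}V_B=\frac12\int_Bq_{j+1}(b)\geq0$, Taylor's formula gives, for $p\leq3$,
\begin{equation}\label{eq:fresh}
\Big|e^{V_B}-\sum_{n<p}\frac{V_B^n}{n!}\Big|_\psi\lesssim g_j^p\exp\Big(\frac12\int_Bq_{j+1}(b)+\frac13\|\psi\|_{j+1,B}+\|z_j\|_B\Big)\leq g_j^pe^{v_B}\,.
\end{equation}

\emph{Products of objects.} Give an old object the size $\|K_j(X)\|_{j,X}$, a new object the size $O(g_j)$ from \eqref{eq:fresh}, and a constant object the size $|c_j(U)|$. Note that $|F_X(0)|\leq\|K_j(X)\|_{j,X}$.

Take a set of objects with union $U$. We combine the histories of its old objects and add the blocks of $U$. This shows that its expected product has norm at most $2^{|U|}$ times the product of the sizes. We may therefore apply Lemma~\ref{lem:tree}. By Lemma~\ref{lem:reblock}, the parameter $\tau$ is $O(g_j)$ for the new objects and $O(\|K_j\|)$ for the others. Hence the sets with at least two objects contribute $O(g_j^2)$ to $\|K_{j+1}\|$.

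\emph{Single objects.} By translation invariance, $\sum_{X\ni x}P_X/\operatorname{area}(X)=\Lambda^{-2}\sum_XP_X$ for almost every $x$. Using \eqref{eq:defq}, \eqref{eq:fresh} and $\E\theta_j=0$, the single objects thus contribute to $K_{j+1}(U)$, up to $O(g_j^2)$,
\[
\sum_{\bar X=U}\big(F_X-F_X(0)\big)-\mathbf 1_{|U|=1}\sum_X\frac1{\operatorname{area}(X)}\int_{X\cap U}P_X(\psi(x))\,\dd x\,.
\]
For each $X$ we add and subtract, at $U=\bar X$, the average of $P_X(\psi(x))$ over $X$. A block contains $L^2$ blocks of the previous level. By \eqref{eq:c3} and Lemma~\ref{lem:reblock}, the subtracted terms have total norm at most $CL^2L^{-3}\|K_j\|$.

The remaining terms cancel when $|\bar X|=1$. If $|\bar X|\geq2$ and $B\subset\bar X$, then $X$ contains one of the at most $4L$ blocks of level $j$ along the inner boundary of $B$. The last bound of Lemma~\ref{lem:contr} shows that these terms contribute at most $CL\cdot L^{-2}\|K_j\|$. This proves the first claim.

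\emph{Second order.} If $\|K_j\|\lesssim g_j^2$, all sets other than single objects and pairs of new objects contribute $O(g_j^3)$. We expand the new objects by \eqref{eq:fresh}. The variables $\int_B\theta_j$ are centred, and independent for disjoint blocks, so their quadratic terms add up to $-\frac12\E(\int_\T\theta_j)^2$. This gives \eqref{eq:second}.
\end{proof}

\section{The flow of the bending rigidity}

The main result of this section is that the map can be iterated up to the size of the torus.

\begin{proposition}\label{prop:flow}
The forms $q_1,\dots,q_J$ defined by \eqref{eq:defq} are admissible, and $\|K_j\|\lesssim g_j^2$ for all $j\leq J$.
\end{proposition}

Let $A'$ be four times the constant in the term $O(g_j^2)$ of Proposition~\ref{prop:step}. Throughout the section we fix $j<J$ and assume that $q_1,\dots,q_j$ are admissible and that $\|K_i\|\leq A'g_i^2$ for $i\leq j$.

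\subsection{Second order computation}

\begin{lemma}\label{lem:pos}
We have
\begin{equation}\label{eq:sumq}
\sum_{i=1}^{j+1}q_i(b)=\beta[\Xi_{\leq j}\Gamma_{\leq j}](b)+O\Big(\sum_{i=1}^jg_i\delta_i\Big)|b|^2\,.
\end{equation}
Moreover, $q_{j+1}$ satisfies the first condition in \eqref{eq:adm} for a suitable $A=A(\rho,L)$.
\end{lemma}

\begin{proof}
For an activity $K$ at level $i\leq j$ and a constant matrix $b$, set
\[
\mathfrak m_j(K)=-\Lambda^{-2}\,\partial_t^2\big|_{t=0}\sum_X\E K\big(X,(tb,0)+\nabla^2(z_i+\dots+z_j)\big)\,.
\]
Lemma~\ref{lem:W} gives $|\mathfrak m_j(K)|\lesssim\kappa_i\|K\||b|^2$. By \eqref{eq:defq}, $q_{j+1}=\beta[\Xi_j\Gamma_j]+\mathfrak m_j(K_j)$.

We apply $\mathfrak m_j$ to \eqref{eq:second} at step $i<j$. Write $\zeta'=\sum_{i<p\leq j}\zeta_p$ and $\xi'=\sum_{i<p\leq j}\xi_p$. Then $\int\theta_i=\Theta_0+t\Theta_1+t^2\Theta_2$, where
\[
\Theta_1=\int\xi_i\{b,\nabla^2(\zeta_i+\zeta')\}+\int\zeta_i\{b,\nabla^2\xi'\}\,,\qquad\Theta_2=\det b\int\xi_i\,.
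\]
We have $\E[\Theta_0\Theta_2]=0$, because $\det\nabla^2(\zeta_i+\zeta')$ has mean zero. Computing $\E\Theta_1^2$, we find
\[
\mathfrak m_j(K_{i+1})=\mathfrak m_j(K_i)-q_{i+1}
+\beta\Big[\Xi_i\sum_{i\leq p\leq j}\Gamma_p+\Gamma_i\sum_{i<p\leq j}\Xi_p\Big]+\mathfrak m_j(\cE_{i+1})\,.
\]
Summing over $i<j$ gives
\begin{equation}\label{eq:exact}
\sum_{i=1}^{j+1}q_i=\beta[\Xi_{\leq j}\Gamma_{\leq j}]+\sum_{i=1}^j\mathfrak m_j(\cE_i)\,,
\end{equation}
which proves \eqref{eq:sumq}.

Next we bound $\mathfrak m_j(\cE_i)-\mathfrak m_{j-1}(\cE_i)$ for $i<j$, using the third derivative of $\cE_i(X)$ in the direction $\psi=\nabla^2z_j$. We have $\|\psi\|_{i,X}\leq L^{i-j}\sum_B\|\psi\|_{j,B}$, where the sum is over at most $|X|$ blocks of level $j$. We also have $\|\psi\|_{j,B}W^j_\omega(t\psi)\leq W^j_{\omega\cup\{B\}}(\psi)$ for histories $\omega$ at level $i$ and $|t|\leq1$. By Lemma~\ref{lem:W}, the difference is $O(L^{i-j}g_i^3\kappa_i)|b|^2$. Subtracting \eqref{eq:exact} for $j-1$ from \eqref{eq:exact} for $j$ thus yields
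\[
q_{j+1}(b)=\beta[\Xi_j\Gamma_{\leq j}+\Xi_{\leq j-1}\Gamma_j](b)+O(g_j^3\kappa_j)|b|^2\,.
\]

The main term is at most $C_Lg_j^2\kappa_j|b|^2$, by Lemma~\ref{lem:frd} and \eqref{eq:Xi}. For a lower bound, note that when $|k|\leq1/\ell_j$,
\[
\Gamma_{\leq j}\geq(S_0-S_{j+1})/Q_j\geq\hat\rho\,\gamma_j\geq c\,\ell_j^4/\kappa_j\,.
\]
Since $\Lambda\geq L\ell_j$, we have $\Lambda^{-2}\sum_{|k|\leq1/\ell_j}\{b,k\otimes k\}^2\geq c\,\ell_j^{-6}|b|^2$. The main term is therefore at least $c\,g_j^2\kappa_j|b|^2$. Neither of these two constants depends on $A$ or $\fh$, so they determine $A$. The error term is absorbed by taking $\eps_0$ small.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
We first verify the second condition in \eqref{eq:adm} for $a_{j+1}$. Identify unit vectors with angles, and set
\[
\mathsf Pu(\vartheta)=\frac83\int_0^{2\pi}\sin^4(\vartheta-\vartheta')\,u(\vartheta')\,\frac{\dd\vartheta'}{2\pi}\,.
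\]
Since $\frac83\sin^4\vartheta=1-\frac43\cos2\vartheta+\frac13\cos4\vartheta$, the operator $\mathsf P$ is self-adjoint of finite rank. Its non-zero eigenvalues are $1,-\frac23,\frac16$, and $\mathsf P1=1$.

We evaluate \eqref{eq:sumq} at $b=e\otimes e$, where $\{b,k\otimes k\}^2=|e\times k|^4$. The modes $|k|\geq1/\ell_0$ contribute $O(\lambda)$, and the modes $|k|<1/\ell_j$ contribute $O(g_j^2\kappa_j)$. On the annulus $1/\ell_m\leq|k|<1/\ell_{m-1}$ we use Lemma~\ref{lem:acc} and \eqref{eq:Xi}. We also replace the sum by an integral, with relative error $O(\ell_m/\Lambda)$. This annulus contributes
\[
\tfrac12(\kappa_m^2-\kappa_{m-1}^2)\,\mathsf P(1/a_m)\,\big(1+O(g_m^2+L^{-m}+L^{m-j})\big)\,.
\]
Altogether,
\[
a_{j+1}=1+\sum_{m=1}^j\delta_m\mathsf P(\kappa_m/a_m)+O\Big(\lambda+g_j^2\kappa_j+\sum_{m=1}^jg_m\delta_m\Big)\,.
\]

Write $a_m=\kappa_m(1+u_m)$ and $y_m=\sum_{i=1}^m\delta_i\mathsf Pu_i$. By the induction hypothesis, $\kappa_m/a_m=1-u_m+O(g_m^{1/2})$ for $m\leq j$. The last display also holds at the earlier steps. So for $1\leq m\leq j+1$,
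\[
\kappa_mu_m=-y_{m-1}+r_m\,,\qquad
\|r_m\|_\infty\lesssim\lambda+g_m^2\kappa_m+\sum_{i=1}^{m-1}g_i^{1/2}\delta_i\lesssim\bar g^{1/4}g_m^{1/4}\kappa_m\,.
\]
In the last step we used that $g\kappa$ is non-decreasing, so that $g_i\leq g_m\kappa_m/\kappa_i$. We also used $\sum_{i=1}^m\kappa_i^{-p}\delta_i\leq\kappa_m^{1-p}/(1-p)$ for $0\leq p<1$.

It follows that
\[
y_m=\Big(1-\frac{\delta_m}{\kappa_m}\mathsf P\Big)y_{m-1}+\frac{\delta_m}{\kappa_m}\mathsf Pr_m\,.
\]
The operator in brackets has $L^2$ norm at most $1+\frac23\delta_m/\kappa_m\leq(\kappa_m/\kappa_{m-1})^{2/3}$. All norms are equivalent on the range of $\mathsf P$, so
\[
\|y_j\|_\infty\lesssim\bar g^{1/4}g_j^{1/4}\sum_{m=1}^j(\kappa_j/\kappa_m)^{\frac23+\frac14}\delta_m\lesssim\bar g^{1/4}g_j^{1/4}\kappa_j\,.
\]
Hence $\|u_{j+1}\|_\infty\lesssim\bar g^{1/4}g_{j+1}^{1/4}$, which is at most $g_{j+1}^{1/4}$ for small $\eps_0$.

Together with Lemma~\ref{lem:pos}, this shows that $q_1,\dots,q_{j+1}$ are admissible. Proposition~\ref{prop:step} now applies. For large $L$ it gives $\|K_{j+1}\|\leq\frac12A'g_j^2\leq A'g_{j+1}^2$.
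\end{proof}

\section{The two-point function}

Apply the first map in \eqref{eq:rev} for $i=0,\dots,j-1$ to a sample of $\nu$, with independent noises $\eta_i$. Let $\nu_j$ be the law of the resulting field, and $G_j$ its covariance. By Lemma~\ref{lem:frd},
\begin{equation}\label{eq:GG}
G_j=R_{0,j}^2\,G+O(\ell_j^4/\kappa_j)\,.
\end{equation}
By induction from \eqref{eq:HS}, \eqref{eq:step} and \eqref{eq:RG}, any polynomial $\mathcal O$ in the Hessian satisfies
\[
\E_{\nu_j}\mathcal O=Z_j\big(\mathcal O\,\cZ(K_j)\big)\big/Z_j\big(\cZ(K_j)\big)\,.
\]

\begin{proposition}\label{prop:two}
For $1\leq j<J$ and every mode $k\neq0$,
\[
|k|^5\Big|G_j(k)-\sum_{j\leq m<J}\Gamma_m(k)\Big|\lesssim\frac{g_j+(\ell_j/\Lambda)^{1/2}}{\ell_j\kappa_j}\,.
\]
\end{proposition}

\begin{proof}
Fix $a\in\{1,2\}$. Define, with $B$ ranging over the $j$-blocks,
\[
\mathcal O=\ell_j^2\kappa_j^{1/2}\,\partial_a\operatorname{tr}b(0)\,,\qquad
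\mathcal O_B=\ell_j^{-1}\kappa_j^{1/2}\int_Be^{-ik\cdot x}\operatorname{tr}b(x)\,\dd x\,.
\]
The quantity to be estimated is
\[
I=\E_{\nu_j}\Big[\mathcal O\sum_B\mathcal O_B\Big]=-i\ell_j\kappa_j\,k_a|k|^4G_j(k)\,.
\]

\emph{Marked activities.} Let $s,t$ be commuting variables with $s^2=t^2=0$. In the step that produces $K_j$, multiply by $(1+s\mathcal O)\prod_B(1+t\mathcal O_B)$. This adds objects $t\mathcal O_B$ with support $B$, and an object $s\mathcal O$ supported on the four blocks containing the origin. Each has $|\cdot|_\psi\lesssim\exp(\frac13\|\psi\|_{j,B})$ for a block $B$ in its support. This fits into the part of $e^{v_B}$ left unused in \eqref{eq:fresh}. We obtain an activity
\[
K_j+sK_j^s+tK_j^t+stK_j^{st}\,.
\]

In each later step $m\geq j$ we keep the same $q_{m+1}$, $l_{m+1}$ and $c_m$. Each polymer $X$ now gives four old objects. The one marked by $s$ contains the origin, and we give it the support $\bar X\cup(-\bar X)$. We also add constant objects $-st\,c_m^{st}(U)$, where $c_m^{st}$ is defined from $K_m^{st}$ as in \eqref{eq:defq}. The identity \eqref{eq:RG} holds as before. Comparing coefficients of $st$ gives
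\begin{equation}\label{eq:I}
I=\sum_{j\leq m<J}\sum_Uc_m^{st}(U)+\frac{Z_J(K_J^{st}(\T))}{Z_J(1+K_J(\T))}\,.
\end{equation}
The denominator is $1+O(g_J)$. This follows from Lemma~\ref{lem:W} and from $\E|T(\chi_J,\phi_J)|\lesssim g_J$, a consequence of \eqref{eq:S}, \eqref{eq:Q} and \eqref{eq:Xi}.

\emph{Bounds.} We measure $K^t$ by $\|\cdot\|$, and $K^s,K^{st}$ by $\|K\|_\Sigma=\sum_X2^{|X|}\|K(X)\|_{m,X}$. The single objects define three linear maps, which we bound using Lemma~\ref{lem:reblock}.
\begin{itemize}
\item The activity $K^t$ is odd in $b$, so $F_X(0)=0$. By \eqref{eq:c1} its map has norm at most $CL^2L^{-1}$.
\item The activity $K^s$ is odd in $b$, and also odd under $x\mapsto-x$. The terms $\dd F_X(0)(b(0),0)$ thus cancel between $X$ and $-X$, which have the same support. By \eqref{eq:c2} its map has norm at most $CL^{-2}$.
\item The constant part of $K^{st}$ is subtracted. By \eqref{eq:c1} its map has norm at most $CL^{-1}$.
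\end{itemize}
Pairs consisting of an $s$-object and a $t$-object give a bilinear contribution to $K_{m+1}^{st}$, of size $O(\|K^s_m\|_\Sigma\|K^t_m\|)$. Every other set contains an unmarked object. By Lemma~\ref{lem:tree} these sets contribute $O(g_m)$ times $\|K_m^s\|_\Sigma$, $\|K_m^t\|$ and $\|K^{st}_m\|_\Sigma+\|K^s_m\|_\Sigma\|K^t_m\|$ respectively.

Consider the rescaled norms
\[
L^{\frac74(m-j)}\|K_m^s\|_\Sigma\,,\qquad L^{-\frac54(m-j)}\|K_m^t\|\,,\qquad L^{\frac12(m-j)}\|K_m^{st}\|_\Sigma\,.
\]
In these norms the three linear maps contract by a factor $\frac14$. All three quantities are $O(1)$ at $m=j$, so they remain $O(1)$.

\emph{Comparison with the Gaussian field.} Let $\mathring K$ be the marked activities obtained by deleting all unmarked objects at every step. They have the same symmetries and obey the same bounds. Subtracting the two recursions shows that $K_m-\mathring K_m$ has rescaled norms $O(g_m)$.

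The activity $\mathring K_J$ represents the expectation of the inserted factor over $z_j,\dots,z_{J-1}$. Evaluating it at $\psi=0$ gives
\[
-i\ell_j\kappa_j\,k_a|k|^4\sum_{j\leq m<J}\Gamma_m(k)=\sum_{j\leq m<J}\sum_U\mathring c_m^{st}(U)+\mathring K_J^{st}(\T,0)\,.
\]
This differs from \eqref{eq:I} by $O\big(\sum_mg_mL^{-(m-j)/2}+L^{-(J-j)/2}\big)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=1/|k|$ and $\tau=g(\ell)+|k|+(\Lambda|k|)^{-1/2}\leq3$. Choose $j$ such that $u=\ell_j|k|$ lies in $(u_0\tau^{1/4}/L,\,u_0\tau^{1/4}]$, where $u_0$ is small in terms of $L$. Then $j<J$, and $j\geq1$ if $k_0$ is small. By \eqref{eq:S}, $1\geq R_{0,j}(k)\geq1-C_Lu^2\geq\frac12$.

Slow variation bounds $\kappa(\ell)/\kappa_j$ and $g_j/g(\ell)$ by $1/u$. Combining Proposition~\ref{prop:two}, \eqref{eq:GG} and $\Gamma_{\leq j-1}\lesssim\ell_j^4/\kappa_j$, we get
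\[
R_{0,j}^2\,|k|^4\kappa(\ell)G(k)=|k|^4\kappa(\ell)\Gamma_{\leq J-1}(k)+O(u^{-3}\tau+u^3)\,.
\]
By Lemma~\ref{lem:acc} and \eqref{eq:adm}, the first term on the right is $1+O(\tau^{1/4})$. Therefore $|k|^4\kappa(\ell)G(k)=1+O(\tau^{1/4})$, and we conclude by \eqref{eq:g}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:hex} and~\ref{thm:flat}]
We first bound the high modes. Wick's rule and the inequality $|k\times p|^4\leq|k+p|^2|k|^3|p|^3$ give $\E_\mu\mathcal I\leq C\Lambda^2$. Since $\mathcal I\geq0$, Jensen's inequality yields
\[
\exp\big(\tfrac14\E_\nu\|\Delta h\|_{L^2}^2\big)\leq e^{\E_\mu\mathcal I}\,\E_\mu e^{\frac14\|\Delta h\|^2_{L^2}}\leq e^{C\Lambda^2}\,.
\]
Thus $\Lambda^{-2}\sum_k|k|^4G(k)\leq C$. The modes $|k|>k_0$ therefore contribute $O(1)$ to
\[
\E_\nu|\nabla h(0)|^2=\Lambda^{-2}\sum_k|k|^2G(k)\qquad\text{and}\qquad\E_\nu h(0)^2=\Lambda^{-2}\sum_kG(k)\,.
\]

For $\eps=0$, the asymptotics of $\kappa_{\rm eff}$ is immediate from Theorem~\ref{thm:main}. Summing over $k$ gives $\E_\nu|\nabla h(0)|^2\sim\frac1{2\pi}\int_1^\Lambda\frac{\dd\ell}{\ell\kappa(\ell)}$, which has the stated asymptotics.

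For $\eps>0$ we have $\kappa(\ell)\asymp\ell^{\eps/2}$. Theorem~\ref{thm:main} bounds $G(k)$ above by a multiple of $|k|^{-4+\eps/2}$ for all $|k|\leq k_0$. After decreasing $\eps_0$, it gives a matching lower bound when $|k|$ and $(\Lambda|k|)^{-1}$ are small. Summing over $k$ gives the claims on the slope and the height. Finally, by Jensen's inequality, the third component of $\mathbf n$ has mean at least $(1+\E_\nu|\nabla h(0)|^2)^{-1/2}$.
\end{proof}

\section{Moment estimates for the weights}\label{sec:weights}

In this section we prove Lemma~\ref{lem:W}. We use only admissibility, Lemma~\ref{lem:frd} and \eqref{eq:Xi}.

Fix $\omega$ and let $n=|\omega|$. For $m\leq j$ write $(b_m,\sigma_m)=\psi_j+\sum_{m\leq i<j}\nabla^2z_i$. For an $m$-block $B\in\omega$, let $u_B$ and $\tilde u_B$ be the functions
\[
\kappa_m^{1/2}\big(\ell_mb_m,\ \ell_m^{-1}\zeta_{m-1}\big)\qquad\text{and}\qquad
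(g_m\kappa_m)^{-1}\big(\ell_m^2\sigma_m,\ \xi_{m-1}\big)\,,
\]
restricted to $B$ and rescaled to the unit square. Put $M=\sum_{B\in\omega}\int_Bq_{m(B)}(b_{m(B)})$. By independence,
\begin{equation}\label{eq:split}
\E W^j_\omega(\psi_j)\leq\E\exp\Big(\frac M2+\frac C\fh\sum_{B\in\omega}\|u_B\|_{C^2}\Big)\;\E\exp\Big(\frac C\fh\sum_{B\in\omega}\|\tilde u_B\|_{C^2}\Big)\,.
\end{equation}

\subsection{A Gaussian criterion}

\begin{lemma}\label{lem:gauss}
Let $f_1,\dots,f_n$ be smooth random functions on the unit square, depending linearly on a centred Gaussian field. Suppose that $\sum_r\|f_r\|_{C^4}\leq(vn)^{1/2}$ on the unit ball of its Cameron--Martin space. Then, for $t\geq0$,
\[
\sum_r\E\|f_r\|_{C^2}^2\leq Cvn\,,\qquad
\E\exp\Big(t\sum_r\|f_r\|_{C^2}\Big)\leq e^{C(tv^{1/2}+t^2v)n}\,.
\]
\end{lemma}

\begin{proof}
The hypothesis implies that $\sum_r\pm\partial^\alpha f_r(x_r)$ has variance at most $Cvn$, for all $|\alpha|\leq4$, all points $x_r$ and all signs. Average over the signs and the points, and use the embedding $H^4\subset C^2$. This gives the first bound.

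It follows that $\sum_r\|f_r\|_{C^2}$ has mean at most $Cv^{1/2}n$. It is also a supremum of centred Gaussian variables of variance at most $Cvn$. A supremum $X$ of centred Gaussian variables of variance at most $\varsigma^2$ satisfies $\E e^{t(X-\E X)}\leq e^{t^2\varsigma^2/2}$, by Gaussian concentration \cite[Chapter~5]{BLM}. This gives the second bound.
\end{proof}

We will also use the Sobolev inequality in the form
\begin{equation}\label{eq:sob}
\sum_{B\text{ of level }m}\sup_B|f|^2\leq C\ell_m^{-2}\|(1+\ell_m|\nabla|)^2f\|_{L^2}^2\,.
\end{equation}

The stress function is now easy to treat. Write $\xi_p=\Xi_p^{1/2}w_p$ with independent white noises $w_p$, and $\sigma_m=\sum_{p\geq m}\nabla^2\xi_p$. For $w_p\in L^2$, the bounds \eqref{eq:Xi} and \eqref{eq:sob} give
\[
\sum_{B\in\omega}\|\tilde u_B\|_{C^4}^2\leq C_L\sum_{m\geq1}\Big(\sum_{p\geq m-1}L^{(m-p)/2}\|w_p\|_{L^2}\Big)^2\leq C_L\sum_p\|w_p\|_{L^2}^2\,.
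\]
By Cauchy--Schwarz, Lemma~\ref{lem:gauss} applies with $v=C_L$. The second factor in \eqref{eq:split} is thus at most $e^{C_Ln/\fh}$.

\subsection{The tilted height field}

We add a level $-1$, with
\[
S_{-1}=1\,,\quad R_{-1}=\hat\rho\,,\quad\tilde\gamma_{-1}=\Gamma_{-1}=(1-\hat\rho)|k|^{-4}\,,\quad
\kappa_{-1}=\delta_{-1}=\kappa_0\,,\quad\delta_0=0\,.
\]
Then $\kappa_p=\sum_{-1\leq i\leq p}\delta_i$ for all $p\geq-1$.

Let $\PP^0$ be the law under which $\varphi_{-1}$ is Gaussian with covariance $|k|^{-4}$ and
\[
\varphi_{p+1}=R_p\varphi_p+\eta_p\,,\qquad\eta_p=(R_p\Gamma_p)^{1/2}w_p\qquad(-1\leq p<j)\,,
\]
with independent white noises $w_p$. Put $b_p=\nabla^2\varphi_p$ and $\zeta_p=\varphi_p-\varphi_{p+1}$. By \eqref{eq:rev} and induction, the law $\PP$ of the height variables in \eqref{eq:split} is $\PP^0$ tilted by $\exp(-\frac12\sum_{i=1}^j\int_\T q_i(b_i))$.

Let $\tilde\PP$ be $\PP$ tilted by $e^{M/2}$. Let $\Omega_i$ be the union of the $i$-blocks of $\omega$, which is empty for $i\leq0$. Then $\tilde\PP$ is a centred Gaussian measure, with squared Cameron--Martin norm
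\[
\cH=\|b_{-1}\|_{L^2}^2+\sum_p\|w_p\|_{L^2}^2+\sum_{i=1}^j\int_{\T\setminus\Omega_i}q_i(b_i)\,.
\]
The next lemma says that the rigidity left outside $\omega$ controls the field on $\omega$ on average.

\begin{lemma}\label{lem:key}
On the Cameron--Martin space of $\tilde\PP$ we have $\sum_{B\in\omega}\|u_B\|_{C^4}\leq C_L(n\cH)^{1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to the curvatures.} For $m\geq0$ we have $\zeta_m=\tilde\gamma_mQ_m\varphi_m-\eta_m$. By the definition of $Q_m$, the first term equals $\ell_m^2Y_mb_m$, for a multiplier $Y_m$ of range $\ell_{m+1}$ with $|Y_m|\leq C_L(\ell_m|k|)^2$.

Let $Y$ range over the multipliers $(\ell_m\partial)^\alpha$ and $(\ell_m\partial)^\alpha Y_m$ with $|\alpha|\leq4$. They have range $\ell_{m+1}$ and are bounded by $C_L(1+\ell_m|k|)^6$. For an $m$-block $B$, set
\[
s_B=\ell_m\kappa_m^{1/2}\max_Y\sup_B|Yb_m|\,.
\]
Let $\omega^+$ consist of the blocks of $\omega$ and their sub-blocks of the previous level, so that $|\omega^+|\leq C_Ln$. By \eqref{eq:sob}, Lemma~\ref{lem:frd} and Cauchy--Schwarz, the terms $\eta_m$ contribute at most $C_L(n\cH)^{1/2}$ to $\sum_B\|u_B\|_{C^4}$. It remains to prove the same bound for $\sum_{B\in\omega^+}s_B$.

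\emph{Step 2: representation by the finer scales.} Fix $m\geq0$. For each $-1\leq i\leq m$,
\begin{equation}\label{eq:chain}
b_m=R_{i,m}b_i+\sum_{i\leq p<m}R_{p+1,m}\nabla^2\eta_p\,.
\end{equation}
Define
\[
H_i=\sum_{i\leq p<m}\frac{S_p-S_{p+1}}{\kappa_p}+\frac{S_m}{\kappa_m}\geq0\,.
\]
Exchanging the order of summation shows that $\sum_{i\leq m}\delta_iH_i=1$. We apply $\delta_iH_i$ to \eqref{eq:chain} and sum over $i$. This gives
\[
b_m=\sum_{i\leq m}\delta_iH_iR_{i,m}b_i+N_m\,,\qquad
N_m=\sum_{p<m}\Big(\sum_{i\leq p}\delta_iH_i\Big)R_{p+1,m}\nabla^2\eta_p\,.
\]
Since $(S_p-S_{p+1})R_{i,m}=R_{i,p}(1-R_p)S_m$, the bounds \eqref{eq:S} give
\[
H_iR_{i,m}\leq C_L\kappa_m^{-1}(1+\ell_m|k|)^{-28}\,.
\]
So the kernel of $YH_iR_{i,m}$ is bounded by $C_L\ell_m^{-2}\kappa_m^{-1}$, and it has range $2\ell_{m+1}$. Let $B^*$ be the $2\ell_{m+1}$-neighbourhood of $B$. We obtain
\begin{equation}\label{eq:sB}
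s_B\leq\frac{C_L}{\ell_m\kappa_m^{1/2}}\int_{B^*}\sum_{i\leq m}\delta_i|b_i|+s'_B\,,\qquad
s'_B=\ell_m\kappa_m^{1/2}\max_Y\sup_B|YN_m|\,.
\end{equation}

\emph{Step 3: the noise.} We have $R_{p+1,m}^2R_p\Gamma_p\leq S_m\tilde\gamma_p$. Lemma~\ref{lem:frd}, together with $1-\hat\rho\leq C|k|^2$ when $p=-1$, gives
\[
\kappa_m(1+\ell_m|k|)^{16}|k|^4S_m\tilde\gamma_p\leq C_LL^{p-m}\,.
\]
By \eqref{eq:sob}, the sum of $(s'_B)^2$ over all blocks of all levels is at most
\[
C_L\sum_m\Big(\sum_{p<m}L^{(p-m)/2}\|w_p\|_{L^2}\Big)^2\leq C_L\cH\,.
\]
Hence $\sum_{B\in\omega^+}s'_B\leq C_L(n\cH)^{1/2}$.

\emph{Step 4: the blocks outside $\omega$.} In \eqref{eq:sB} we split $b_i$ according to whether the point lies in $\Omega_i$. Let
\[
\varrho^2=\sum_{i\leq j}\delta_i|b_i|^2\mathbf 1_{\T\setminus\Omega_i}\,.
\]
Then $\|\varrho\|_{L^2}^2\leq C_L\cH$ by \eqref{eq:adm}. By Cauchy--Schwarz, $\sum_{i\leq m}\delta_i|b_i|\mathbf 1_{\T\setminus\Omega_i}\leq\kappa_m^{1/2}\varrho$. The total contribution of these terms is therefore at most $C_L\int f\varrho$, where
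\[
f=\sum_{B\in\omega^+}\ell_{m(B)}^{-1}\mathbf 1_{B^*}\,.
\]
For each $r\geq0$, the set $B^*$ meets the neighbourhoods of at most $C_L$ blocks of level $m(B)+r$. Thus $\|f\|_{L^2}^2\leq C_L\sum_{B\in\omega^+}\sum_{r\geq0}L^{-r}\leq C_Ln$, and the contribution is at most $C_L(n\cH)^{1/2}$.

\emph{Step 5: the blocks of $\omega$.} An $i$-block $B'\in\omega$ meeting $B^*$ contributes to \eqref{eq:sB} at most
\[
\frac{C_L\delta_i}{\ell_m\kappa_m^{1/2}}\,\ell_i^2\,\frac{s_{B'}}{\ell_i\kappa_i^{1/2}}\leq C_L\bar g^2L^{i-m}s_{B'}\,.
\]
For a given $B'$, this happens for at most $C_L$ blocks $B$ at each level $m\geq i$. Collecting the three contributions,
\[
\sum_{B\in\omega^+}s_B\leq C_L(n\cH)^{1/2}+C_L\bar g^2\sum_{B\in\omega}s_B\,.
\]
All the $s_B$ are finite, so for small $\eps_0$ the last term is absorbed into the left side.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
By Lemma~\ref{lem:key}, we can apply Lemma~\ref{lem:gauss} to the $u_B$ under $\tilde\PP$, with $v=C_L$. Its first bound and \eqref{eq:adm} give $\tilde\E M\leq C_L\bar g^2n$. By Jensen's inequality,
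\[
\E e^{M/2}=\big(\tilde\E e^{-M/2}\big)^{-1}\leq e^{C_L\bar g^2n}\,.
\]
The first factor in \eqref{eq:split} equals $\E e^{M/2}\cdot\tilde\E\exp(\frac C\fh\sum_B\|u_B\|_{C^2})$. Using the second bound of Lemma~\ref{lem:gauss}, we conclude that
\[
\E W^j_\omega(\psi_j)\leq\exp\big(C_L(\bar g^2+\fh^{-1})n\big)\,.
\]
This is at most $2^n$ when $\fh$ is large and $\eps_0$ is small in terms of $L$.
\end{proof}

\appendix
\section{Facts about polymers}

Both lemmas below are standard; see \cite{Bry}. We prove them in the form used above.

\begin{lemma}\label{lem:reblock}
For large $L$, every polymer satisfies $121^{|\bar X|}|X|\leq C2^{|X|}$.
\end{lemma}

\begin{proof}
A tour of a spanning tree visits all blocks of $X$ in fewer than $2|X|$ steps. Any $L$ consecutive blocks of the tour lie in at most $9$ blocks of the next level. Hence $|\bar X|\leq9(1+2|X|/L)$.
\end{proof}

\begin{lemma}\label{lem:tree}
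Consider objects $a$ with supports $U_a$ and sizes $w_a\geq0$, divided into at most three classes. For class $r$, let
\[
\tau_r=\sup_B\sum_{a\text{ in class }r:\ U_a\supset B}w_a11^{|U_a|}\,.
\]
For each $r$ impose one of two conditions: a set contains exactly $p_r$ objects of class $r$, or it contains at least $p_r$ of them. In the second case assume $27\tau_r\leq1$. Then, for every polymer $U$,
\[
\sum_{\mathcal A}\prod_{a\in\mathcal A}w_a4^{|U_a|}\leq e^{|U|}\prod_r(27\tau_r)^{p_r}\,,
\]
where the sum is over the sets $\mathcal A$ satisfying these conditions for which $U\cup\bigcup_{a\in\mathcal A}U_a$ is connected.
\end{lemma}

\begin{proof}
Divide the sizes in class $r$ by $27\tau_r$. It then suffices to bound the sum without conditions by $e^{|U|}$, assuming $\sum_r\tau_r\leq\frac19$.

Let $t_N$ be the supremum over blocks $B$ of the sum over non-empty sets of at most $N$ objects whose supports have a connected union containing $B$. In the sum rooted at $U$, each connected component of $\bigcup_aU_a$ contains one of the at most $9|U|$ blocks that meet $U$. Different components contain different blocks. The sum over sets of at most $N$ objects is therefore at most $(1+t_N)^{9|U|}$.

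Now apply this bound with $U$ the support of an object containing $B$. If $t_N\leq\frac19$, it gives
\[
t_{N+1}\leq\sup_B\sum_{U_a\supset B}w_a(4e)^{|U_a|}\leq\tfrac19\,.
\]
Since $t_0=0$, we have $t_N\leq\frac19$ for all $N$, and the claim follows.
\end{proof}

\end{document}
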